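\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\renewcommand{\L}{{\mathbb L}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Bun}{\mathfrak{Bun}}
\newcommand{\Khat}[1]{\widehat K_0(\mathit{Var}_{#1})}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fm}{{\mathfrak m}}
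\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fH}{{\mathfrak H}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\cd}{cd}

\begin{document}
\sloppy
\title{On the Motivic Tamagawa Number of a Semisimple Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple group, split or not, over the function field of a curve in characteristic zero. We prove a motivic form of Weil's conjecture on Tamagawa numbers: if $G$ is simply connected, the motive of the stack of torsors under any smooth affine model of $G$ with connected fibres is an explicit motivic Euler product. The identity holds in the completed $K$-ring of varieties, modulo the torsor relations for all connected algebraic groups. After also identifying isogenous groups, we compute the motivic Tamagawa number of every semisimple $G$. For split $G$ we obtain, in these rings, the formula conjectured by Behrend and Dhillon.
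\end{abstract}

\maketitle

\section{Introduction}

Fix a field $k$ of characteristic zero and a smooth projective geometrically connected curve $C$ over $k$, with function field $F$. As in \cite{BD}, the class of a variety or stack $X$ in the dimensional completion $\Khat{k}$ is denoted by $\mu(X)$ and called its motive.

Over a finite field, Lang's theorem says that a torsor under a connected algebraic group has as many points as the group. We impose this on motives. Let $R_k$ be the quotient of $\Khat{k}$ by the torsor relations for all families of connected algebraic groups, linear or not. Lang also showed that isogenous connected groups have equally many points. Imposing this as well gives a quotient $R'_k$ of $R_k$. The Hodge--Deligne polynomial factors through both rings.

Let $G$ be any semisimple group over $F$, and let $\cG$ be a smooth affine group scheme over $C$ with connected fibres and generic fibre $G$. Our main result is that, for simply connected $G$,
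\[
\mu(\Bun_\cG)=\L^{\dim\Bun_\cG}\prod_{x\in C}\frac{\L^{\dim G}}{\mu(\cG_x)}
\qquad\text{in }R_k\,.
\]
The right hand side is a motivic Euler product. For general $G$ the formula holds in $R'_k$, after multiplying this side by the motive of the finite scheme of components of $\Bun_\cG$. Thus the motivic Tamagawa number does not depend on the model, and it equals $1$ for every simply connected group.

For split $G$ the formula was conjectured by Behrend and Dhillon \cite{BD}, who proved it for ${\rm SL}_n$ and for $C={\mathbb P}^1$. They asked whether it can be proved with Eisenstein series, and they pointed out that Weil's conjecture itself concerns all forms of $G$. We treat all forms, including anisotropic and ramified ones. Two limitations should be stated. Behrend and Dhillon impose the torsor relations for the one group $G$ only. Our rings are quotients of theirs, and we do not prove their conjecture in their finer ring. We also do not treat positive characteristic.

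Over number fields, Weil's conjecture is due to Langlands \cite{La} for split groups, to Lai \cite{Lai} for quasi-split groups, and to Kottwitz \cite{Kot}, with Chernousov's Hasse principle for $E_8$, in general. Over global function fields it is due to Harder \cite{Ha} for split groups and to Gaitsgory and Lurie \cite{GL} in general. For constant groups, the Hodge numbers of the stack are known \cite{Te,LS}, and so is the rational Voevodsky motive of the stack of vector bundles \cite{HP}. We know of no earlier formula of this generality for non-split groups in a $K$-ring of varieties.

We follow the plan of Langlands, Lai and Kottwitz. Motivic Eisenstein series were introduced by Kapranov \cite{Ka}. The interpretation of the trace formula through the Hitchin fibration is Ng\^o's \cite{N1,N2}. We use the Euler products of Bilu \cite{Bi}, a sieve in the style of \cite{VW,BH}, and a notion of equidistribution close to that of Faisant \cite{Fa}.

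In Section~\ref{rings} we set up the rings and the sieve. In Section~\ref{main} we define the Tamagawa number and state the theorem.

In Section~\ref{galois} we show that, for computing motives, torsors under a quasi-split simply connected group may be assumed generically trivial. This takes the place of the Hasse principle.

In Section~\ref{qs} we prove the theorem for these groups, by showing that sections of the basic affine space equidistribute.

In Section~\ref{general} we compare an arbitrary $G$ with its quasi-split simply connected inner form, by means of a Hitchin fibration whose fibres are torsors under connected groups.

\section{Motives and the Torsor Relations}\label{rings}

\subsection{The torsor relations}

Throughout, $K$ and $K'$ denote field extensions of $k$. For a $K$-variety $S$, let $\Khat{S}$ be the completion of $K_0(\mathit{Var}_S)[\L^{-1}]$ with respect to relative dimension. We write $h=O(\L^d)$ if $h$ lies in the closed subgroup generated by the $\mu(X)\L^{-n}$ with $\dim(X/S)-n\le d$. Forgetting the base is denoted by $\int_S$. All stacks have linear stabilizers, and their motives are defined as in \cite[\S2]{BD}. For equidimensional $X$ we put
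\[
\nu(X)=\mu(X)\,\L^{-\dim X}\,,
\]
using the relative dimension when we work over a base.

\begin{defn}
Let $R_K$ be the quotient of $\Khat{K}$ by the closed ideal generated by the elements $\mu(P)-\mu(H)$. Here $H$ is a smooth group scheme of finite type with connected fibres over a $K$-variety, and $P$ is an $H$-torsor. Let $R'_K$ be the quotient obtained by adding the elements $\mu(H)-\mu(H')$, for all isogenies $H\to H'$ of such group schemes.
\end{defn}

These rings are complete and separated for the induced filtration. A connected group acts trivially on its own cohomology, and an isogeny is an isomorphism on rational cohomology. Hence, for $K={\mathbb C}$, the Hodge--Deligne polynomial factors through both. Identities are understood in $R_K$ unless we say otherwise.

\begin{lemma}\label{fibre}
Let $S$ be a $K$-variety and $h\in\Khat{S}$. If $h_s=O(\L^d)$ in $R_{K'}$ for all $K'$ and all $s\in S(K')$, then $\int_Sh=O(\L^{d+\dim S})$ in $R_K$. The same holds if $S$ is a stack of finite type and $h$ is a linear combination of finite type stacks over $S$.
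\end{lemma}
\begin{proof}
The hypothesis at a generic point of $S$ is witnessed by finitely many varieties, scissor relations and torsors. These spread out over an open subset, and we conclude by noetherian induction. If $S$ is a stack, stratify it by quotients $[S_i/{\rm GL}_{n_i}]$ and pull back to the $S_i$.
\end{proof}

In particular, two families have the same motive if their fibres do. We often use this without comment.

\begin{lemma}\label{twist}
Let $H$ be a connected algebraic group over $K$.
\begin{enumerate}
\item If $H$ is linear, $\nu(H)$ is invertible, with inverse $O(1)$.
\item If $H$ is linear, twisting an $H$-variety by an $H$-torsor does not change its motive.
\item If $V\subset H$ is finite and commutative, $\mu(H/V)=\mu(BV)\mu(H)$.
\item For $V$ finite and commutative, $\mu(BV)=1$ in $R'_K$. If $K$ is algebraically closed, this holds in $R_K$.
\end{enumerate}
\end{lemma}
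\begin{proof}
For (1), embed $H$ in ${\rm GL}_n$ and use $\nu({\rm GL}_n)=\nu(H)\nu({\rm GL}_n/H)$. For (2), note that $P\times X\to P\times^HX$ is an $H$-torsor, and cancel $\mu(H)$. For (3), note that $H/V\to BV$ is an $H$-torsor. For (4), embed $V$ in a torus and apply (3).
\end{proof}

\subsection{Euler products}

Let $C^\circ\subset C_K$ be open, and let $\Conf_n$ be the variety of reduced effective divisors of degree $n$ on $C^\circ$. For $X\to C^\circ$ and any effective divisor $D$, let $X(D)$ be the variety of sections of $X$ over $D$.

The construction $X\mapsto(X(D))_{D\in\Conf_n}$ extends to a multiplicative map $a\mapsto N_D(a)$ from $\Khat{C^\circ}$ to $\Khat{\Conf_n}$, see \cite{Bi} and \cite[\S6]{BH}. It satisfies $N_D(\L)=\L^n$ and
\begin{equation}\label{add}
N_D(a+b)=\int_{D=D'+D''}N_{D'}(a)N_{D''}(b)\,.
\end{equation}
If $a=O(\L^d)$ then $N_D(a)=O(\L^{nd})$. So for $a=O(\L^{-2})$ the Euler product
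\[
\prod_{x\in C^\circ}(1+a_x)=\sum_{n\ge0}\int_{D\in\Conf_n}N_D(a)
\]
converges to an element of $1+O(\L^{-1})$. It is multiplicative in $1+a$: sort pairs of divisors by their intersection and use \eqref{add}. Removing a reduced divisor $D$ from $C^\circ$ divides it by $N_D(1+a)$.

\subsection{A sieve}

Let $Y$ be a $K$-variety parametrizing sections of some $X\to C^\circ$, and let $Z\subset X$ be closed. Let $Y^\circ\subset Y$ consist of the sections avoiding $Z$, and $Y_D\subset Y$ of those mapping $D$ into $Z$.

\begin{lemma}\label{sieve}
Suppose that $\dim Y_D\le d-2\deg D$ for all reduced $D$ of degree at most $l$, over all extensions of $K$. Then
\[
\mu(Y^\circ)=\sum_{n<l}\int_{D\in\Conf_n}N_D(-1)\,\mu(Y_D)+O(\L^{d-l})\,.
\]
\end{lemma}
\begin{proof}
Suppose a section meets $Z$ over a reduced divisor $\Sigma$ of degree less than $l$. By \eqref{add} it contributes $N_\Sigma(1-1)$ to the sum. This is $1$ if $\Sigma$ is empty and $0$ otherwise. The pairs $(s,D)$ with $s$ among the remaining sections are dominated by the triples $(s,D\subset D')$ with $\deg D'=l$ and $s\in Y_{D'}$. These have dimension at most $d-l$.
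\end{proof}

Here is the main special case. Let $X$ be a vector bundle, let $Z$ have codimension at least $2$ in each fibre, and let $Y$ be an affine space of sections which maps onto $X(D)$ whenever $\deg D\le l$. Then
\begin{equation}\label{linear}
\mu(Y^\circ)\,\L^{-\dim Y}=\prod_{x\in C^\circ}\nu(X_x\setminus Z_x)+O(\L^{-l})\,.
\end{equation}
The product depends only on the motives of the $Z(D)$. By Lemma~\ref{twist}(2), it does not change if $(X,Z)$ is twisted by a torsor under a semisimple group scheme over $C^\circ$.

\section{The Main Theorem}\label{main}

\subsection{Models}

Let $G$ be a semisimple group over $F$. A {\em model }of $G$ is a smooth affine group scheme $\cG$ over $C$ with connected fibres and generic fibre $G$. The stack $\Bun_\cG$ of $\cG$-torsors is smooth \cite[Proposition~1]{He}, of dimension $-\chi(C,\Lie\cG)$. We call a family of torsors {\em bounded }if it lies in an open substack of finite type. The letter $c$ denotes a constant depending only on the models and on the bounds fixed at the time. It may change from line to line.

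Any two models receive a morphism from a common third one, for instance a deep congruence subgroup scheme of either.

\begin{lemma}\label{models}
Let $\cG'\to\cG$ be a morphism of models which is an isomorphism outside a reduced divisor $S$. There is a stack which is an $H$-torsor over $\Bun_\cG$ and an $H'$-torsor over $\Bun_{\cG'}$, where $H$ and $H'$ are connected linear groups with $\nu(H)=\nu(\cG(S))$ and $\nu(H')=\nu(\cG'(S))$.
\end{lemma}
\begin{proof}
Take the stack of $\cG$-torsors trivialized on $nS$, with $n$ large. Put $H=\cG(nS)$, and let $H'\subset H$ be the image of the integral points of $\cG'$ along $S$. The groups $H$ and $H'$ are extensions of $\cG(S)$ and $\cG'(S)$ by unipotent groups.
\end{proof}

\begin{lemma}\label{red}
The locus $\fB_i\subset\Bun_\cG$ where $h^0(\ad E)=i$ is of finite type, and $\dim\fB_i\le c-i$.
\end{lemma}
\begin{proof}
We may assume $k$ algebraically closed. By Steinberg's theorem, $G$ is then the twist of a split group $G_0$ by a Galois cover $\varpi:C'\to C$, whose group $\Gamma$ acts faithfully on $G_0$ by pinned automorphisms. A change of model alters $h^0(\ad E)$ and all dimensions by bounded amounts. So we may replace $\cG$ by the smooth group scheme $(\varpi_*G_0)^\Gamma$. Its torsors $E$ form an open and closed substack of the stack of $\Gamma$-equivariant $G_0$-bundles $E'$ on $C'$, and $\ad E=(\varpi_*\ad E')^\Gamma$.

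The $G_0$-bundles with degree of instability $m$ form a stack of finite type and of dimension at most $c-m$, see \cite[Lemma~3.1]{BD}. On it $h^0(\ad E')\le m+c$, because the graded pieces of $\ad E'$ are semistable, and those of positive slope have total degree $m$. So on any substack where the stabilizers have constant dimension, the sum of the dimension and the stabilizer dimension is at most $c$. The same bound holds for equivariant bundles, since a given $E'$ has only finitely many equivariant structures up to isomorphism. This gives $\dim\fB_i\le c-i$.

The nilradical $\mathfrak n\subset\ad E'$ of the canonical parabolic is $\Gamma$-stable of degree $m$. Riemann--Roch for $(\varpi_*\mathfrak n)^\Gamma$ gives $h^0(\ad E)\ge m/|\Gamma|-c$. Hence $\fB_i$ is bounded.
\end{proof}

So $\mu(\Bun_\cG)=\sum_i\mu(\fB_i)$ converges.

\subsection{The Tamagawa number}

Choose a non-empty reduced divisor $S$ such that $\cG$ is semisimple over $C^\circ=C\setminus S$. Let $\cG^*$ be the quasi-split simply connected inner form of $\cG$ over $C^\circ$, with generic fibre $G^*$. Let $\widetilde C\to C^\circ$ be the \'etale cover formed by its simple roots. Its maximal torus $T$ is the Weil restriction of $\Gm$ from $\widetilde C$. In $\Khat{C^\circ}$ we have
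\[
\nu(T)=1-\mu(\widetilde C)\L^{-1}+O(\L^{-2})\,,\qquad
\nu(\cG^*/B)=1+\mu(\widetilde C)\L^{-1}+O(\L^{-2})\,,
\]
the second by the Bruhat decomposition. Hence $\nu(\cG^*)=1+O(\L^{-2})$.

\begin{defn}
We put
\[
\vol(\cG)=\nu(\cG(S))\prod_{x\in C^\circ}\nu(\cG^*_x)\,,\qquad
\tau(G)=\nu(\Bun_\cG)\vol(\cG)\,.
\]
We call $\tau(G)$ the {\bf motivic Tamagawa number }of $G$.
\end{defn}

For a reduced divisor $D$ on $C^\circ_K$, the groups $\cG(D)$ and $\cG^*(D)$ have the same motive in $R'_K$, by Lemma~\ref{twist}(2) and the isogeny relation. This already holds in $R_K$ if $G$ is simply connected, and, by the Bruhat decomposition, if $G$ is split. In these rings $\vol(\cG)$ is therefore independent of $S$, and it is what we mean by $\prod_{x\in C}\nu(\cG_x)$. By Lemma~\ref{models}, $\tau(G)$ is then independent of the model.

Let $\Pi$ be the finite \'etale $k$-scheme whose geometric points are the coinvariants of $\Gal(\overline F/\overline kF)$ in $\pi_1(G)$. It is the scheme of components of $\Bun_\cG$, see \cite[Theorem~2]{He}.

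\begin{theorem}\label{thm}
Let $G$ be a semisimple group over $F$.
\begin{enumerate}
\item If $G$ is simply connected, then $\tau(G)=1$ in $R_k$.
\item In general, $\tau(G)=\mu(\Pi)$ in $R'_k$. If $G$ is split and $k$ is algebraically closed, this holds in $R_k$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $C$ have genus $g$, let $G$ be split semisimple over $k$, and let $d_1,\ldots,d_r$ be the degrees of its basic invariants. Then
\[
\mu(\Bun_{G,C})=|\pi_1(G)|\,\L^{(g-1)\dim G}\prod_{i=1}^rZ(C,\L^{-d_i})
\]
in $R'_k$. If $G$ is simply connected or $k$ is algebraically closed, this holds in $R_k$.
\end{corollary}
\begin{proof}
We have $\nu(G)=\prod_i(1-\L^{-d_i})$, by \cite[Proposition~2.1]{BD}. Sorting divisors by their multiplicities gives $\prod_{x\in C}(1-\L^{-d})^{-1}=Z(C,\L^{-d})$.
\end{proof}

\begin{example}
Let $C'\to C$ be an \'etale double cover, and let $\cG$ be the special unitary group of an Azumaya algebra of degree $n$ on $C'$ with unitary involution. Then $\nu(\cG^*)=\prod_{i=2}^n(1-\epsilon^i\L^{-i})$, where $\epsilon=\mu(C')-1$ over $C$. So $\nu(\Bun_\cG)$ is the product, over $2\le i\le n$, of $Z(C,\L^{-i})$ for even $i$ and $Z(C',\L^{-i})/Z(C,\L^{-i})$ for odd $i$.
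\end{example}

\subsection{Small models}\label{small}

We are free to choose the model. For $x\in S$, let $F_x$ be the completion, $\O_x$ its ring of integers and $\pi_x$ a uniformizer. Choose a lattice $\Lambda^0_x$ in $\fg\otimes F_x$ and put $\Lambda_x=\pi_x^N\Lambda_x^0$. For large $N$, the group $\cK_x=\exp\Lambda_x$ is the group of integral points of a smooth model with Lie algebra $\Lambda_x$ and unipotent special fibre, obtained by iterated dilatation. We call the resulting models {\em small}.

A torsor under a small model is a torsor on $C^\circ$, together with an orbit $e\cK_x$ of sections over the punctured disc at each $x\in S$. A subgroup of $G$ with Lie algebra $\mathfrak h$ inherits the lattices $\mathfrak h\cap\Lambda_x$, and a quotient of it inherits their images.

We shall use finitely many statements which follow from the implicit function theorem once $N$ is large. They hold simultaneously after all extensions $K/k$, and we take $N$ large enough for all of them.

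\section{Input from Galois Cohomology}\label{galois}

We need three known cases of Serre's conjectures. Let $F'$ be a field of characteristic zero.
\begin{enumerate}
\item[(G1)] If $\cd F'\le2$ and $H$ is quasi-split and simply connected, without factors of type $E_8$, then $H^1(F',H)=1$. See \cite{BP,Gi,Ch}.
\item[(G2)] If $\cd F'\le2$, a torsor under the split group $E_8$ is trivial if it becomes trivial over a cyclic extension of degree $2$, $3$ or $5$. See \cite{Gi}, and also \cite{Gi2}.
\item[(G3)] If $\cd_\ell F'\le1$ for $\ell=2,3,5$, every torsor under the split group $E_8$ is trivial. See \cite[\S4.4]{Se}.
\end{enumerate}

\begin{proposition}\label{descent}
Let $G$ be quasi-split and simply connected over $K(C)$, let $E$ be a $G$-torsor, and let $f\in R_K$. Suppose that $f$ vanishes in $R_{K'}$ whenever $E$ is trivial over $K'(C)$. Then $f=0$.
\end{proposition}
\begin{proof}
Suppose that $f$ is not $O(\L^{-m})$, for some $m$. Say that $K'/K$ {\em sees }$f$ if the image of $f$ in $R_{K'}$ is not $O(\L^{-m})$. This property passes to subextensions. It also passes to directed unions, since its failure is witnessed by finitely many varieties. We construct a field $\Omega$ which sees $f$ and such that $E$ is trivial over $\Omega(C)$. This contradicts the hypothesis.

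{\em The field $\Omega$.} Suppose $K'$ sees $f$, and let $P$ be a torsor under a connected linear $K'$-group. Then some residue field of $P$ sees $f$. Otherwise $f\nu(P)=O(\L^{-m})$ by Lemma~\ref{fibre}, contradicting Lemma~\ref{twist}(1). By transfinite iteration, we find an extension which sees $f$ and trivializes all such $P$. Then we pass to a maximal algebraic extension which sees $f$. Repeat these two steps countably often and let $\Omega$ be the union.

The field $\Omega$ sees $f$, but no proper finite extension of it does. All torsors under connected linear $\Omega$-groups are trivial. Applied to Weil restrictions of ${\rm PGL}_n$, this gives $\cd\Omega\le1$. Hence $\cd\Omega(C)\le2$.

{\em The Galois group of $\Omega$.} Let $\Gamma$ be the group of a finite Galois extension of $\Omega$. We claim that $\Gamma$ is quasi-elementary, that is, an extension of a $q$-group by a cyclic group of order prime to $q$, for some prime $q$.

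Suppose not. By Solomon's induction theorem \cite{So}, there is an integral combination $y$ of the $\Z[\Gamma/H]$, $H\ne\Gamma$, such that $1-y$ lies in the kernel of $G_0(\Z\Gamma)\to G_0({\mathbb Q}\Gamma)$. This kernel has square zero \cite{Sw}. Hence
\[
1=2y-y^2=\sum_{H\ne\Gamma}a_H\,\Z[\Gamma/H]\qquad\text{in }G_0(\Z\Gamma)\,,
\]
for suitable integers $a_H$. By the torsor relations, $\nu$ is multiplicative in exact sequences of tori. So $1-\L^{-1}=\prod_H\nu(T_H)^{a_H}$, where $T_H$ is the torus of units of the fixed field $\Omega_H$. Let $n_H\ge2$ be the degree of this field.

Consider the variety of non-zero non-units in $\Omega_H$. It has dimension less than $n_H$. Over each of its residue fields $\Omega_H$ ceases to be a field, so each contains a proper finite extension of $\Omega$ and does not see $f$. By Lemma~\ref{fibre},
\[
f\nu(T_H)=f\,(1-\L^{-n_H})+O(\L^{-m-1})\,.
\]
It follows that $f(1-\L^{-1})=f(1+\L^{-2}b)+O(\L^{-m-1})$, with $b\in\Z[[\L^{-1}]]$. So $f=O(\L^{-m})$ in $R_\Omega$, which is false. This proves the claim.

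{\em Triviality of $E$.} By Shapiro's lemma, we may assume $G$ absolutely almost simple over a finite extension $F'$ of $\Omega(C)$. By (G1), only $E_8$ remains.

A quasi-elementary group has a normal subgroup of order prime to $30$ whose quotient is a solvable $\{2,3,5\}$-group. This is clear if $q\le5$. If $q\ge7$, it holds because a $q$-group acts trivially on a cyclic $\{2,3,5\}$-group. Let $\Omega_1$ be the union of all towers of cyclic extensions of degree $2$, $3$ or $5$ over $\Omega$. Its absolute Galois group then has order prime to $30$, so $\cd_\ell F'\Omega_1\le1$ for $\ell=2,3,5$. By (G3), $E$ becomes trivial over a finite tower of such extensions. By (G2), it is trivial.
\end{proof}

\section{The Case of a Quasi-Split Group}\label{qs}

In this section $G$ is quasi-split and simply connected, and $\cG$ is a small model equal to $\cG^*$ over $C^\circ$.

\subsection{Sections of $G/U$}

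Let $B=TU$ be a Borel subgroup over $C^\circ$, let $U^-$ be opposite to $U$, and put $X=G/U$. Let $A\subset T$ be the maximal split subtorus.

A simple relative root $\alpha$ determines a parabolic subgroup, with derived group $Q_\alpha$ and derived Levi subgroup $M_\alpha$. Each $M_\alpha$ is a Weil restriction of ${\rm SL}_2$ or of a quasi-split ${\rm SU}_3$. The positive generators $\alpha^\vee$ of the groups $X_*(A\cap M_\alpha)$ form a basis of $X_*(A)$. We call $\lambda\in X_*(A)$ {\em $n$-deep }if $\langle\alpha,\lambda\rangle\ge n$ for all $\alpha$. Limits over $\lambda$ are taken as the depth tends to infinity.

For $H=U$ or $Q_\alpha$, let $\mathcal H^\lambda$ be the model of $H$ inherited from the lattices $\Ad(\lambda(\pi_x))\Lambda_x$. There is a representable morphism $\Bun_{\mathcal H^\lambda}\to\Bun_\cG$. Its fibre over $E\in\Bun_\cG(K)$ consists of the sections $s$ of $E/H$ over $C^\circ_K$ with
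\[
s\in e\,\cK_x\,\lambda(\pi_x)^{-1}H\qquad\text{for all }x\in S\,.
\]
For $H=U$, denote this fibre by $Y_\lambda(E)$, and put $d_\lambda=\dim\Bun_{\cU^\lambda}-\dim\Bun_\cG$. The group $\cU^\lambda$ is an iterated central extension of vector bundles. So $\Bun_{\cU^\lambda}$ is of finite type, and
\begin{equation}\label{unip}
\nu(\Bun_{\cU^\lambda})=1\,.
\end{equation}

\begin{lemma}\label{dim}
Let $D$ be an effective divisor on $C_K^\circ$, and let $\lambda$ be $(c+\deg D)$-deep. For every $E$, the fibres of $Y_\lambda(E)\to(E/B)(D)$ have dimension at most $d_\lambda+c-\deg D\cdot\dim G/B$. The constant $c$ does not depend on $E$ or $D$.
\end{lemma}
\begin{proof}
The tangent space of $Y_\lambda(E)$ at $s$ is $H^0$ of a twisted form of $\fg/\fu$, of Euler characteristic $d_\lambda$. The tangent space of the fibre is $H^0$ of the subsheaf of sections lying in $\mathfrak b/\fu$ along $D$. This subsheaf has a filtration whose graded pieces do not depend on $s$ or $E$. One is a fixed bundle with generic fibre $\ft$. The others have the form $\mathcal N_\beta(\langle\beta,\lambda\rangle S-D)$, with $\mathcal N_\beta$ fixed and $\beta$ a positive relative root. Only the first has $H^1$.
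\end{proof}

\subsection{Equidistribution}

Let $D$ be an effective divisor on $C^\circ_K$ and $j$ a $K$-point of $(E/U)(D)$. Let $Y_\lambda(E,j)\subset Y_\lambda(E)$ be defined by $s|_D=j$, and put
\[
\delta_\lambda(E,j)=\mu\big(Y_\lambda(E,j)\big)\,\L^{\deg D\cdot\dim X-d_\lambda}\,.
\]

\begin{proposition}\label{equi}
Fix $m$, a bounded family of torsors $E$, and a bound on $\deg D$. There is an $n_0$ such that
\[
\delta_\lambda(E,j)=\delta_{\lambda'}(E,j')+O(\L^{-m})
\]
for all $K$, all such $E$ and $D$, all $j,j'\in(E/U)(D)$, and all $n_0$-deep $\lambda,\lambda'$.
\end{proposition}
\begin{proof}
{\em Step 1: Weil restrictions of ${\rm SL}_2$.} Here $X$ is the orbit of a vector $v$ in a vector bundle, and its complement has codimension $2$. We have $\cK_xv=v+\Lambda_xv$, and $\lambda(\pi_x)$ acts on $v$ by a power of $\pi_x$. So the conditions at $S$ and $D$ define an affine space of sections. For bounded $E$ and deep $\lambda$, it has dimension $d_\lambda-\deg D\cdot\dim X$ and maps onto the sections over any divisor of bounded degree disjoint from $D$. By \eqref{linear},
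\begin{equation}\label{sl2}
\delta_\lambda(E,j)=\delta_D+O(\L^{-m})\,,\qquad\delta_D=\prod_{x\in C^\circ\setminus D}\nu(X_x)\,.
\end{equation}
Note that $\delta_D$ is a unit independent of $E$.

{\em Step 2: reduction to rank one.} Assume the proposition for all $M_\alpha$. Fix $\alpha$, and write $\lambda=\lambda_0+n\alpha^\vee$, with $\langle\alpha,\lambda_0\rangle$ in a fixed finite range. Let $Y_\alpha$ be the fibre of $\Bun_{\mathcal Q_\alpha^{\lambda_0}}$ over $E$, and let $d_\alpha=\dim\Bun_{\mathcal Q_\alpha^{\lambda_0}}-\dim\Bun_\cG$.

A point $y\in Y_\alpha$ determines a torsor $E_y$ under a small model $\mathcal M$ of $M_\alpha$. This model depends only on $\langle\alpha,\lambda_0\rangle$, so only finitely many occur. The fibre of $Y_\lambda(E)\to Y_\alpha$ over $y$ is the variety $Y_{n\alpha^\vee}(E_y)$ for the group $M_\alpha$, and the expected dimensions add. If $\bar j$ is the image of $j$ in $(E/Q_\alpha)(D)$, then
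\begin{equation}\label{fub}
\delta_\lambda(E,j)=\L^{\deg D\cdot\dim G/Q_\alpha-d_\alpha}
\int_{y\in Y_\alpha,\ y|_D=\bar j}\delta_{n\alpha^\vee}(E_y,j)\,.
\end{equation}

The morphism $\Bun_{\mathcal Q_\alpha^{\lambda_0}}\to\Bun_{\mathcal M}$ is smooth and of finite type, and $\dim\Aut E$ is bounded. So Lemma~\ref{red} gives
\begin{equation}\label{tail}
\dim\{y\in Y_\alpha: h^0(\ad E_y)=i\}\le d_\alpha+c-i\,.
\end{equation}
By Lemma~\ref{dim} the integrand in \eqref{fub} is $O(\L^c)$. Hence the $y$ with $i>m+c$ contribute $O(\L^{-m})$. For the other $y$, the torsors $E_y$ are bounded, and the proposition for $M_\alpha$ applies. We conclude that, for deep $\lambda$ and modulo $O(\L^{-m})$, the class $\delta_\lambda(E,j)$ depends only on $\bar j$ and on $\lambda$ modulo $\alpha^\vee$.

Now vary $\alpha$. The point $j$ lifts to a trivialization of $E$ over $D$. By the Bruhat decomposition, $G(\O_D)$ is generated by the subgroups $Q_\alpha(\O_D)$. So $j$ is joined to $j'$ by a chain in which consecutive points have the same image in some $(E/Q_\alpha)(D)$. Any two $(n+c)$-deep cocharacters are joined by steps $\pm\alpha^\vee$ through $n$-deep ones. The errors lie in a subgroup, so they do not accumulate. This proves the proposition for $G$.

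{\em Step 3: Weil restrictions of ${\rm SU}_3$.} Regard the hermitian space as a quadratic space of dimension $6$, and let $G'\supset G$ be the Weil restriction of its spin group. It is quasi-split, and its rank one subgroups are Weil restrictions of ${\rm SL}_2$. So the proposition holds for $G'$, by Steps 1 and 2.

Let $v$ be an isotropic vector with stabilizer $U$ in $G$. Its stabilizer in $G'$ is a group $Q_\beta$, and $G'/Q_\beta$ is the Weil restriction of the punctured isotropic cone. The orbit $X=Gv$ is open in it and stable under scalars. Its complement has codimension $2$: geometrically, the cone consists of the non-zero pairs of a vector and a covector which pair to zero, and $X$ is the part where both are non-zero.

Add to $\Lambda^0_x$ a lattice in $\Lie Q_\beta$. This gives a small model of $G'$ with $\cK'_xv=\cK_xv$. Let $E'$ be the torsor induced by $E$. Given a deep $\lambda$ for $G$, choose a deep $\lambda'$ for $G'$ with the same weight on $v$. Lift $j$ to a point $j'$ of $(E'/U')(D)$. Then $Y_\lambda(E)$ is the locus in $Y_\beta$ of sections which stay in $X$, and $d_\lambda=d_\beta$.

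Let $Y''\subset Y_{\lambda'}(E',j')$ be the preimage of this locus, and normalize its motive as in the definition of $\delta_{\lambda'}(E',j')$. We compute this class in two ways. By \eqref{fub}, \eqref{tail} and \eqref{sl2}, it is $\delta_D\,\delta_\lambda(E,j)+O(\L^{-m})$, where $\delta_D$ is the unit attached to $M_\beta$. On the other hand, $Y''$ is defined by avoiding a subset of codimension $2$ in $E'/B'$ over $C^\circ\setminus D$. By Lemma~\ref{dim}, the sieve of Lemma~\ref{sieve} applies. By the proposition for $G'$, each of its terms is independent of $\lambda'$ and $j'$, up to $O(\L^{-m})$. Hence so is $\delta_\lambda(E,j)$.

Steps 1 and 3 cover all $M_\alpha$, so Step 2 finishes the proof.
\end{proof}

Taking $D=0$, we see that
\[
\delta(E)=\lim_\lambda\mu\big(Y_\lambda(E)\big)\L^{-d_\lambda}\in R_K
\]
exists, uniformly in bounded families. It is compatible with extensions of $K$. Suppose $E$ is trivialized over $D$, and let $\Theta\subset X(D)$ be locally closed. All fibres of $Y_\lambda(E)\to X(D)$ have the same normalized limit, and $\mu(X(D))$ is invertible. So
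\begin{equation}\label{jets}
\lim_\lambda\mu\{s\in Y_\lambda(E):s|_D\in\Theta\}\,\L^{-d_\lambda}=\delta(E)\,\frac{\mu(\Theta)}{\mu(X(D))}\,,
\end{equation}
uniformly when $E$ and $\deg D$ are bounded.

\subsection{Independence of the torsor}

Let $\delta\in R_k$ be the value of $\delta(E)$ at the trivial torsor.

\begin{proposition}\label{const}
For all $K$ and all $E\in\Bun_\cG(K)$, we have $\delta(E)=\delta$.
\end{proposition}
\begin{proof}
By Proposition~\ref{descent} we may assume that $E$ is generically trivial. Then $E$ reduces to $B$ over $C^\circ_K$, so it is trivial on every formal disc. The group $G$ is rational, hence satisfies weak approximation. So $E$ arises from the trivial torsor by modifications at finitely many closed points $x\in C_K^\circ$.

Write $F_x$ and $\O_x$ for the completions of $C_K$ at such a point. The group $G(F_x)$ is generated by $U(F_x)$ and $U^-(F_x)$, hence by $U(F_x)$ and $G(\O_x)$. So it suffices to compare a torsor $E$, trivialized over $\O_x$ by a section $e$, with the torsor $E_1$ obtained by replacing $e$ by $eu$, where $u\in U(F_x)$.

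Choose a principal congruence subgroup $\cK\subset G(\O_x)$ so small that $\cK$ and $\cK_1=u^{-1}\cK u$ both lie in the first congruence subgroup. Then $e\cK U=eu\cK_1U$. The sections which satisfy this condition at $x$, and the usual conditions elsewhere, form a subvariety of both $Y_\lambda(E)$ and $Y_\lambda(E_1)$. For $D$ a large multiple of $x$, it is defined by $s|_D\in\Theta$ in the first and by $s|_D\in\Theta_1$ in the second. Here $\Theta$ and $\Theta_1$ are the orbits of the base point of $X(D)$ under $\cK$ and $\cK_1$.

These are orbits of unipotent groups, hence affine spaces. Their codimensions are the colengths of the images of $\Lie\cK$ and $\Lie\cK_1$ in $(\fg/\fu)\otimes\O_x$. These agree, because $\Ad(u)$ has determinant $1$ on $\fg/\fu$. Now \eqref{jets} gives $\delta(E)=\delta(E_1)$.
\end{proof}

\subsection{The constant}

Let $\overline T\supset T$ be the Weil restriction of the affine line from $\widetilde C$. Choose each $\Lambda^0_x$ to be a sum of lattices in $\fu^-$, $\ft$ and $\fu$, taking in $\ft$ the ring of integers of $\widetilde C$ above $x$. Then $\cK_x=\cK_x^-\cK_x^T\cK_x^+$.

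\begin{proposition}\label{value}
We have $\delta=\prod_{x\in C^\circ}\nu(\cG_x)$.
\end{proposition}
\begin{proof}
Let $X^\circ\subset X$ be the union of the cells $U^-wB/U$ of codimension at most $1$. Let $\cU^-$ be the inherited model of $U^-$. Let $\mathfrak Z_\lambda$ be the stack of pairs $(E,s)$, where $E$ is a $\cU^-$-torsor and $s\in Y_\lambda(E)$ stays in $X^\circ$ over $C^\circ$. We compute the limit of
\[
\mu(\mathfrak Z_\lambda)\,\L^{-d_\lambda-\dim\Bun_{\cU^-}}
\]
in two ways.

First we fix $E$. These torsors form a bounded family and are trivial over $C^\circ$, and $\nu(\Bun_{\cU^-})=1$. By Lemmas~\ref{dim} and~\ref{sieve}, Formula~\eqref{jets} and Proposition~\ref{const}, the limit is
\begin{equation}\label{first}
\delta\prod_{x\in C^\circ}\nu(X_x^\circ)/\nu(X_x)\,.
\end{equation}

Second, the map $u^-tU\mapsto t$ extends to a $U^-$-invariant map $X\to\overline T$, whose coordinates are indexed by the fundamental weights. At most one coordinate vanishes at a point of $X^\circ$. A pair $(E,s)$ thus determines a function $f$ on $\widetilde C$, with at most one zero in each geometric fibre over $C^\circ$. The condition at $x\in S$ gives $f\in\cK^T_x\lambda(\pi_x)^{-1}$. These conditions at $S$ define an affine space $A_\lambda$ of functions. The divisor of zeros $D_f$ has degree $z=\langle\rho,\lambda\rangle\deg S$, where $\rho$ is the sum of the fundamental weights. Since $2\rho$ is the sum of the positive roots,
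\[
d_\lambda+\dim\Bun_{\cU^-}=\chi(C,\Lie\mathcal T)+2z=\dim A_\lambda+z\,,
\]
where $\mathcal T$ is the inherited model of $T$.

Let us find the fibre over $f$. Away from the zeros of $f$, and along $S$, the section $s$ trivializes $E$. So the fibre is a product of local factors at the zeros. Work at a geometric point $x$ where the coordinate $f_i$ vanishes. The local factor consists of the $u\in U^-(\O_x)\backslash U^-(F_x)$ with $ufU\in X^\circ(\O_x)$.

The union of the big cell and the $i$-th cell is $U_i^-\times L_i/(U\cap L_i)$. Here $L_i$ is the Levi subgroup of the $i$-th simple root, and $U_i^-$ is the unipotent radical of the corresponding opposite parabolic. This reduces us to ${\rm SL}_2$. There $u\in F_x/\O_x$, and the condition is that the vector $(f_i,uf_i)$ be integral and primitive. In other words, $uf_i$ is a unit of $\O_x/f_i$. So the fibre over $f$ is the variety of nowhere vanishing sections over $D_f$ of the line bundle on $\widetilde C$ formed by the negative simple root groups. Its motive is that of $\Gm(D_f)$.

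Let $h$ run through a vector space of functions on $\widetilde C$, with poles of very large order. Then $\nu(\Gm(D_f))$ is the normalized motive of the set of $h$ which do not vanish on $D_f$. Let $W\subset\overline T\times\overline T$ be the open set where at most one coordinate of the first point vanishes, and the same coordinate of the second does not. Its complement has codimension $2$. We have shown that our class is the normalized motive of the set of pairs $(f,h)$ which stay in $W$. By \eqref{linear}, its limit is $\prod_{x\in C^\circ}\nu(W_x)$. Finally, over $C^\circ$,
\[
\nu(W)=\nu(T)\big(1+\mu(\widetilde C)\L^{-1}\big)=\nu(X^\circ)\,.
\]
Comparing with \eqref{first} gives $\delta=\prod\nu(X_x)=\prod\nu(\cG_x)$.
\end{proof}

We can now prove Theorem~\ref{thm} for $G$. By \eqref{unip},
\[
1=\L^{-\dim\Bun_\cG}\int_{E\in\Bun_\cG}\mu\big(Y_\lambda(E)\big)\L^{-d_\lambda}\,.
\]
The integrand is $O(\L^c)$, by Lemma~\ref{dim}, and it tends to $\delta$ uniformly on each $\fB_i$. By Lemma~\ref{red} we may pass to the limit. Since $\cG(S)$ is unipotent, we get
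\begin{equation}\label{qsdone}
1=\nu(\Bun_\cG)\,\delta=\tau(G)\,.
\end{equation}

\begin{remark}
Sections~\ref{galois} and~\ref{qs} use the torsor relations for linear groups only.
\end{remark}

\section{The General Case}\label{general}

Now let $G$ be any semisimple group over $F$. We make each construction for both $G$ and $G^*$, and mark the second with a star. Let $Z$ be the kernel of the universal covering of $\cG$ over $C^\circ$. Define the finite \'etale $k$-group $V=H^1_c(C^\circ_{\overline k},Z)$, and note that $H^2_c(C^\circ_{\overline k},Z)=\Pi$.

\subsection{The Hitchin fibration}

Over $C^\circ$, the Lie algebra $\fg$ is a twist of $\fg^*$ by a torsor under the adjoint group. So the two have the same adjoint quotient $p:\fg\to\fc$. We use the following facts, see \cite[\S\S1.2, 2.1, 2.2]{N2}.

The complement of the regular locus $\fg^{\rm reg}$ has codimension at least $2$. The map $\fg^{\rm reg}\to\fc$ is smooth and surjective, and $[\fg^{\rm reg}/G]\to\fc$ is a gerbe banded by a smooth commutative group scheme $J$, the regular centralizer. For a quasi-split group, this map has a section, the Kostant section. Taking preimages under the universal covering gives an exact sequence $1\to Z\to J^*\to J\to1$.

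For $x\in S$, choose a regular semisimple $\gamma_x\in\fg\otimes F_x$, and let $\gamma^*_x$ be the point of the Kostant section with the same invariants. Write $\fg\otimes F_x=\ft_x\oplus\fm_x$, where $\ft_x$ is the centralizer of $\gamma_x$ and $\fm_x$ is the image of $\ad\gamma_x$. There is a canonical isomorphism $\ft_x\cong\ft^*_x$, compatible with $p$ and taking $\gamma_x$ to $\gamma_x^*$. Take small models with $\Lambda_x^0=\Lambda_\ft\oplus\Lambda_\fm$, using the same $\Lambda_\ft$ and the same $N$ for both groups. Put
\[
\Xi_x=\gamma_x+\pi_x^N\big(\Lambda_\ft\oplus[\gamma_x,\Lambda_\fm]\big)\,.
\]
For large $N$, the set $\Xi_x$ is $\cK_x$-stable. Each orbit meets the slice $\gamma_x+\pi_x^N\Lambda_\ft$ in one point, with stabilizer $\exp(\pi_x^N\Lambda_\ft)$. The map $p$ embeds this slice in $\fc(F_x)$. Its image $\Psi_x$ is the same for both groups.

Choose also a closed point $x_0\in C^\circ$, and a $k$-point $\sigma$ of $\fc(2x_0)$ with the following property. It vanishes at $x_0$, and for each geometric simple factor, the basic invariant of top degree vanishes to order exactly one. Such jets form a dense open subset of an affine space, so $\sigma$ exists.

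\begin{defn}
Let $\fH_n$ be the stack of pairs $(E,\phi)$, where $E$ is a $\cG$-torsor and $\phi$ is an everywhere regular section of $\ad E$ over $C^\circ$, such that $p(\phi)|_{2x_0}=\sigma$ and $\pi_x^n\phi\in\Ad(e)\Xi_x$ for all $x\in S$.
\end{defn}

Let $A_n$ be the variety of sections $a$ of $\fc$ over $C^\circ$ with $a|_{2x_0}=\sigma$ and $\pi_x^n\cdot a\in\Psi_x$ for all $x\in S$. Here $\Gm$ acts on $\fc$ through homotheties of $\fg$. Both $\fH_n$ and $\fH^*_n$ map to $A_n$.

\begin{proposition}\label{hitchin}
The stack $\fH_n$ is of finite type, and
\[
\mu(\fH_n)=\mu(\Pi)\,\mu(BV)\,\mu(\fH^*_n)\,.
\]
\end{proposition}
\begin{proof}
Let $a\in A_n(K)$. Let $\cJ_a$ be the smooth commutative group scheme on $C_K$ which equals $a^*J$ over $C^\circ$ and has integral points $\exp(\pi_x^N\Lambda_\ft)$ at $x\in S$. Its generic fibre is a torus $T_a$. Put $\cP_a=\Bun_{\cJ_a}$. We study the fibre of $\fH_n$ over $a$, assuming at first that $K$ is algebraically closed.

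{\em Monodromy.} Let $t$ be a parameter at a point $x$ above $x_0$, and consider a simple factor, with Coxeter number $h$. Lift $a$ to a Puiseux series with values in a Cartan subalgebra. By the choice of $\sigma$ it has valuation $1/h$, and its leading coefficient is killed by all basic invariants except the top one. By Kostant \cite{Kos}, this coefficient is a regular eigenvector of a Coxeter element. So inertia at $x$ acts on $X_*(T_a)$ through a Coxeter element $w$. In particular $T_a$ is anisotropic over $K((t))$.

{\em Finite type.} Pull back to the cover $C'$ in the proof of Lemma~\ref{red}, which is \'etale over $x_0$. Then $\phi$ becomes a section of $\ad E'$, with poles bounded in terms of $n$. If $E'$ is very unstable, it has a reduction to a maximal parabolic $\mathfrak p$ for which all slopes of $\ad E'/\mathfrak p$ are very negative. Then $\phi$ lies in $\mathfrak p$, which is impossible because $T_a$ is anisotropic. So $\fH_n$ is of finite type.

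{\em The fibre is a $\cP_a$-torsor.} Any two objects over $a$ are locally isomorphic on $C_K$, with automorphism group $\cJ_a$. So we need only find one object. The group $G$ is quasi-split over $K(C)$, so there is a $\phi\in\fg\otimes K(C)$ with $p(\phi)=a$. At the finitely many points where $\phi$ violates the local conditions, choose a local element with invariants $a$ which satisfies them. It is conjugate to $\phi$, because $H^1(K((t)),T_a)=0$. Modifying the trivial torsor accordingly gives an object.

A global section of $\cJ_a$ is a semisimple element with constant eigenvalues. It is congruent to $1$ along $S$, hence trivial. So $\cP_a$ is a smooth commutative group scheme, locally of finite type.

{\em The group $\cP^*_a$ is connected.} We use the following fact, see \cite[\S6]{N1} and \cite{He}. Let $\mathcal T$ be a smooth commutative model, with connected fibres, of a torus $T$ over $K(C)$. Then $\pi_0(\Bun_{\mathcal T})$ is the group of Galois coinvariants of $X_*(T)$. Modification at a point $x$ induces the natural surjection onto it from the inertial coinvariants $\pi_0(T(F_x))$.

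Apply this to the fibrewise identity component of $\cJ^*_a$ and to a point $x$ above $x_0$. We find that $T_a^*(F_x)$ acts transitively on $\pi_0(\cP^*_a)$. This group is the product of a pro-unipotent group and the finite group of fixed points of $w$ on the torus. The latter has order $\det(1-w)$, which is the order of the centre of $G^*$. So it equals the centre. But the centre lies in $\cJ_a^*(\O_x)$, and so acts trivially. Hence $\cP_a^*$ is connected.

{\em Comparison.} Let $\iota:C^\circ\to C$ be the inclusion. There is an exact sequence of \'etale sheaves $1\to\iota_!Z\to\cJ_a^*\to\cJ_a\to1$. We have $H^2(C_K,\cJ_a^*)=0$, because tori have no higher cohomology over $K(C)$ and its completions. So we get an exact sequence
\[
0\longrightarrow V\longrightarrow\cP_a^*\longrightarrow\cP_a\longrightarrow\Pi\longrightarrow0\,.
\]
The obstruction to lifting a torsor to the small model of the universal cover defines a morphism $\Bun_\cG\to\Pi$ over $k$. On the fibre over $a$, it is equivariant for $\cP_a\to\Pi$.

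Now let $K$ be arbitrary. We have shown that the fibres of $\fH^*_n\to A_n$ are torsors under the connected groups $\cP_a^*$, and that the fibres of $\fH_n\to A_n\times\Pi$ are torsors under $\cP_a^*/V$. Their motives are $\mu(\cP_a^*)$ and $\mu(BV)\mu(\cP_a^*)$, by the torsor relations and Lemma~\ref{twist}(3). We conclude by Lemma~\ref{fibre}.
\end{proof}

\subsection{Passing to the limit}

Put
\[
e_n=n\deg S\cdot\dim G-\sum_{x\in S}\deg x\cdot{\rm val}_x\det(\ad\gamma_x|\fm_x)\,.
\]
This depends only on the $p(\gamma_x)$, so it is the same for $G$ and $G^*$.

\begin{proposition}\label{limit}
There is a unit $u\in R_k$, the same for $G$ and $G^*$, with
\[
\lim_{n\to\infty}\mu(\fH_n)\,\L^{-e_n}=u\,\nu(\Bun_\cG)\,.
\]
\end{proposition}
\begin{proof}
Let $\cV_E$ be the vector bundle which equals $\ad E$ over $C^\circ$ and has the lattice $\Ad(e)(\Xi_x-\gamma_x)$ at $x\in S$. Then $\chi(\cV_E(nS))=e_n-\dim\Bun_\cG$. The sections $\phi$ which satisfy the conditions at $S$ form an affine space under $H^0(\cV_E(nS))$, if there are any.

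Let $\Theta$ be the fibre of $\fg^{*\rm reg}(2x_0)$ over $\sigma$. It is homogeneous under the jet group of the adjoint group. It has a rational point, given by the Kostant section, and the stabilizer is unipotent. So $\mu(\Theta)$ is a unit, and hence so is
\[
u=\mu(\Theta)\,\L^{-2\deg x_0\cdot\dim G}\prod_{x\in C^\circ\setminus x_0}\nu(\fg_x^{*\rm reg})\,.
\]
For a given $E$, the conditions on $\phi$ over $C^\circ$ are twists of the conditions for $\fg^*$ by a torsor under the adjoint group. By Lemma~\ref{twist}(2) and \eqref{linear}, the motive of the fibre of $\fH_n$ over $E$, divided by $\L^{e_n-\dim\Bun_\cG}$, therefore tends to $u$. The convergence is uniform on each $\fB_i$.

It remains to bound the part of $\fH_n$ over $\fB_i$ for large $i$. Let $W$ be a vector bundle with $h^0(W(-nS))>0$. Multiplication of sections has no zero divisors, so Hopf's lemma on bilinear maps gives
\[
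h^0(W)\ge h^0(W(-nS))+h^0(\O(nS))-1\,.
\]
Apply this to the Serre dual of $\cV_E$. On $\fB_i$ we have $h^1(\cV_E)\le i+c$, and so
\[
h^1(\cV_E(nS))\le\max(0,\,i+c-n)\,.
\]
By Lemma~\ref{red}, the part of $\fH_n$ over $\fB_i$ has dimension at most $e_n+c-\min(i,n)$. After division by $\L^{e_n}$ it is negligible when $i$ and $n$ are large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Propositions~\ref{hitchin} and~\ref{limit} give
\[
\nu(\Bun_\cG)=\mu(\Pi)\,\mu(BV)\,\nu(\Bun_{\cG^*})
\]
in $R_k$. Both models are small, so $\vol(\cG)=\vol(\cG^*)$. We have $\tau(G^*)=1$ by \eqref{qsdone}, and therefore
\[
\tau(G)=\mu(\Pi)\,\mu(BV)\,.
\]
If $G$ is simply connected, $\Pi$ and $V$ are trivial, which proves (1). Statement (2) follows from Lemma~\ref{twist}(4).
\end{proof}

\end{document}
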